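# The Communication Complexity of Distributed Convex Optimization in High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each of $M$ workers holds a smooth, strongly convex function on $\mathbb R^d$ with condition number $\kappa$. We prove that minimizing their average to small error $\varepsilon$ takes
$$\Theta\big(d\,(M+\sqrt{M\kappa})\log(1/\varepsilon)\big)$$
bits of communication, once $d$ exceeds a fixed polynomial in $\kappa/\varepsilon$. The lower bound holds for quadratics and for all interactive randomized protocols. It makes no assumption on the form of the messages or on local computation. We also prove that every protocol needs $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds unless it sends nearly $d^2$ bits. In high dimension, these results answer questions of Alistarh and Korhonen and of Arjevani and Shamir.

## 1. Introduction

Grishchenko, Iutzeler, Malick and Amini [GIMA] reduce the communication of distributed learning by sparsifying messages. After identifying a support of size $s^\star$, their method exchanges $\tilde O(\kappa\sqrt{ds^\star}\log(1/\varepsilon))$ coordinates. Their work, like the rest of the compression literature, raises a question that goes back to Tsitsiklis and Luo [TL]: how much communication can *any* method save?

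### 1.1 The problem

Worker $j\in\{1,\dots,M\}$, with $M\ge2$, holds a $1$-strongly convex, $\kappa$-smooth function $f_j:\mathbb R^d\to\mathbb R$. Put $F=\frac1M\sum_j f_j$. To fix the scale, we promise that
$$F(0)-\min F\le1,\qquad \|\nabla f_j(0)\|^2\le2\kappa\quad\text{for all }j.$$
The task is to output $\hat x$ with $F(\hat x)-\min F\le\varepsilon$, with probability at least $2/3$.

We use the blackboard model with public randomness. In each *turn*, one worker, determined by the board, writes a word from a prefix-free code. The word is an arbitrary measurable function of her input and the board. The output is a function of the board. Let $\mathrm{CC}(M,d,\kappa,\varepsilon)$ be the smallest possible worst-case number of bits written.

Broadcasts by a server that holds no data are free in this model. Our lower bounds therefore also hold in the coordinator and point-to-point models.

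### 1.2 Previous results

**Bounds for arbitrary protocols.** Tsitsiklis and Luo [TL] proved a two-party lower bound of order $d\log(1/\varepsilon)$, which is the cost of writing down the answer. Alistarh and Korhonen [AK] obtained a factor $M$ for point-to-point communication. Neither bound grows with $\kappa$. The paper [AK] leaves the dependence on $\kappa$ open and suggests that it may be small.

Quadratic lower bounds are known for exact linear systems and multiplicative-error regression [VWW]; see also [GLP+]. They do not apply at a fixed additive accuracy.

Arjevani and Shamir [AS] proved that *one-round* protocols need $\Omega(d^2)$ bits. They asked for assumption-free lower bounds for multiple rounds.

**Bounds in restricted models.**

- [AS] prove that $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds are needed under a linear-span assumption.
- He, Huang and Yuan [HHY] prove nearly tight bounds for linear-spanning algorithms with worst-case unbiased compressors.
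- Woodworth and Srebro [WS] prove nearly tight bounds for gradient and proximal queries.
- Dereziński, Epperly and Meyer [DEM] prove tight bounds for matrix–vector queries.

These results do not bound general protocols, in which a single bit may depend on a worker's entire input.

**Upper bounds.** Accelerated compressed methods use $\tilde O(d(M+\sqrt{M\kappa})\log(1/\varepsilon))$ uplink bits [LKQR, HHY].

I know of no earlier assumption-free lower bound for interactive protocols that grows polynomially with $\kappa$.

### 1.3 New results

Throughout, $C$ is a sufficiently large absolute constant.

**Theorem 1 (bits).**

(a) If $\kappa\ge CM$, $\varepsilon\le1/C$ and $d\ge(\kappa/\varepsilon)^C$, then even for quadratic inputs,
$$\mathrm{CC}(M,d,\kappa,\varepsilon)=\Omega\big(d\sqrt{M\kappa}\,\log(1/\varepsilon)\big).$$

(b) For all $M\ge2$ and $\kappa\ge1$, if $\varepsilon\le(CM\kappa)^{-4}$ and $d\ge(\kappa/\varepsilon)^C$, then
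$$\mathrm{CC}(M,d,\kappa,\varepsilon)=\Theta\big(d(M+\sqrt{M\kappa})\log(1/\varepsilon)\big).$$

In a *round*, all workers write one message simultaneously.

**Theorem 2 (rounds).** Let $M$ be even, $\kappa\ge C$, $\varepsilon\le1/C$ and $d\ge(\kappa/\varepsilon)^C$. Even for quadratic inputs, every protocol that writes at most $d^2/((\kappa/\varepsilon)^C\log d)$ bits needs at least
$$\frac{\sqrt\kappa-1}{4}\log\frac1{10\varepsilon}-1$$
rounds.

The leading constant $1/4$ is that of Chebyshev iteration. The exponent of $d$ cannot be improved, since the workers can send their Hessians in one round.

Section 7 derives lower bounds for $\ell_1$-regularized, smooth convex and Lipschitz convex problems, and for multi-pass streaming.

The lower bounds are the contribution of this paper. The upper bound in Theorem 1(b) was known up to logarithmic factors, and Section 6 gives a short proof.

### 1.4 Idea of the proof

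Each worker receives a random matrix $Y_j$. The minimizer is $b+\sum_jy_j$, where the vectors $y_j$ solve
$$y_j=Y_j\Big(b+\sum_{k\ne j}y_k\Big).$$
This is the form used in Peaceman–Rachford splitting and the cavity method.

Alongside an arbitrary protocol, we run a *shadow iteration* for these equations. It is driven by the changes in the posterior means of the $Y_j$. We show that each increment of the shadow iteration is nearly orthogonal to everything already known. Consequently, whenever one worker reduces her residual, almost all of the reduction reappears in the other workers' residuals.

Convex duality shows that the protocol's error is at least a constant times the total residual. An entropy inequality shows that reducing one residual by a constant fraction costs $\Omega(d)$ bits. What remains is an elementary game with $M$ piles.

**Notation.** Logarithms are natural unless indicated. Matrices carry the Frobenius inner product. All implicit constants are absolute.

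## 2. The hard instance

Put $p=1/M$ and $q=1-p$. Define $z\in[0,1)$ by
$$\kappa=1+\frac{z}{pq(1-z)^2},$$
and set
$$a=\frac{z^2p}{q},\quad c=z\Big(1-\frac pq\Big),\quad \gamma=1-z^2,\quad \mu_0=\frac{pq(1-z)}{q+pz},\quad L_0=\frac{p+qz}{1-z}.$$
Direct calculation gives
$$\frac{L_0}{\mu_0}=\kappa,\qquad L_0+q=\frac1{1-z},\qquad \mu_0+q=\frac1{1+zp/q}.\tag{1}$$

In Sections 2–4 we assume $\kappa\ge10^4M$. Then
$$\sqrt{M/\kappa}\le\gamma\le4\sqrt{M/\kappa}\le0.04,\qquad \frac{0.9}M\le a\le\frac2M,\qquad M\mu_0\ge\frac\gamma4.\tag{2}$$
We may assume that $M$ divides $d$. Otherwise, use the first $M\lfloor d/M\rfloor$ coordinates and add $x_k^2/2$ for each remaining coordinate.

Let $P_1,\dots,P_M$ be independent, uniformly random orthogonal projections of rank $pd$. Fix a unit vector $b$, and define
$$Y_j=\frac zq(pI-P_j),\qquad H_j=\mu_0I+(L_0-\mu_0)P_j,\qquad H=\sum_jH_j,$$
$$h(x)=\tfrac12x^\top Hx-\langle b,x\rangle.$$
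The eigenvalues of $Y_j$ are $-z$ and $zp/q$. Hence
$$Y_j^2=aI-cY_j,\qquad H_j=(I+Y_j)^{-1}-qI.\tag{3}$$

Worker $j$ receives
$$f_j(x)=\frac{x^\top H_jx}{2\mu_0}-\frac{\langle b,x\rangle}{\sqrt{M\mu_0}}.$$
Its Hessian has eigenvalues $1$ and $\kappa$, and $F(x)=h(x/\sqrt{M\mu_0})$. From now on we rescale the output and work with $h$.

Since $\nabla f_j(0)=\nabla F(0)$, the promise holds whenever $-\min h=\frac12b^\top H^{-1}b\le1$.

We use one standard concentration result [Me, Theorem 5.17]. A function of independent Haar matrices in $SO(d)$ that is $K$-Lipschitz for the joint Frobenius norm has variance $O(K^2/d)$. The same bound follows for $K$-Lipschitz functions of $(P_1,\dots,P_M)$.

**Lemma 3.** $\mathbb E\,|\min h+\frac12|\le\kappa^{O(1)}/\sqrt d$.

*Proof.* This is a Schwinger–Dyson calculation. Write $S=H^{-1}$, $P=P_1$, $\beta=L_0-\mu_0$, $\tau=\frac1d\operatorname{tr}$ and $m=\mathbb E\tau(S)$. Symmetry and $\tau(HS)=1$ give
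$$\beta\,\mathbb E\tau(PS)=p-\mu_0m.$$

For skew-symmetric $K$, replacing $P$ by $e^{tK}Pe^{-tK}$ preserves the joint law of the inputs. Differentiating $\mathbb E[PS]$ at $t=0$ gives
$$\mathbb E[(I-\beta PS)(KP-PK)S]=0.$$
Take $K=e_ke_l^\top-e_le_k^\top$, read the $(k,l)$ entry, and sum over $k,l$. We use the identity
$$\sum_{k,l}e_k^\top A(e_ke_l^\top-e_le_k^\top)Be_l=\operatorname{tr}A\operatorname{tr}B-\operatorname{tr}(AB^\top)$$
to obtain
$$\Big|\mathbb E\big[(1-\beta\tau(PS))\tau(PS)-(p-\beta\tau(PS))\tau(S)\big]\Big|\le\kappa^{O(1)}/d.$$

The traces are $\kappa^{O(1)}$-Lipschitz functions of the inputs. We may therefore factor the expectations at a further cost of $\kappa^{O(1)}/d$. Multiplying by $\beta$ gives
$$\big|(q+\mu_0m)(p-\mu_0m)-\beta\mu_0m^2\big|\le\kappa^{O(1)}/d.$$
Since $pq=\mu_0(L_0+q-p)$, the left side equals
$$\mu_0|1-m|\,\big(L_0(1+m)+q-p\big).$$
As $\mu_0L_0\ge p^2$, we get $|1-m|\le\kappa^{O(1)}/d$.

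Finally, $\mathbb E\,b^\top Sb=m$ by rotation invariance, and $b^\top Sb$ has variance at most $\kappa^{O(1)}/d$. ∎

## 3. What a transcript can reveal

Consider a deterministic protocol on these inputs. Each state of the board corresponds to a product set of inputs. Given the board, the $P_j$ are therefore independent, and a message changes only its writer's conditional law. Bars denote conditional means given the board.

For $0\prec A\prec I$, define
$$\mathcal E(A)=-p\log\det\frac Ap-q\log\det\frac{I-A}q.$$
This is a sum of binary relative entropies, one for each eigenvalue. Pinsker's inequality gives $\mathcal E(A)\ge2\|A-pI\|_F^2$.

**Lemma 4.** At the end of any protocol,
$$2\,\mathbb E\sum_j\|\bar P_j-pI\|_F^2\ \le\ \mathbb E\sum_j\mathcal E(\bar P_j)\ \le\ \frac4d\,\mathbb E[\text{number of bits}].$$

*Proof.* Condition a uniform rank-$pd$ projection $P$ on an event of probability $\pi>0$. Let $\bar P$ be its conditional mean.

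Realize $P$ as the projection onto the column span of a standard Gaussian $d\times pd$ matrix $Z$. The norm $\|Z\|_F$ is independent of $P$, and symmetry gives $\mathbb E[ZZ^\top\mid P]=dP$. After conditioning, $Z$ therefore has differential entropy
$$\tfrac12pd^2\log(2\pi_0e)-\log(1/\pi),$$
where $\pi_0=3.14\ldots$, and each column has second moment $\bar P/p$. Subadditivity and the Gaussian maximum-entropy bound give
$$-\frac{pd}2\log\det(\bar P/p)\le\log(1/\pi).$$
Apply the same argument to $I-P$ and add. This shows that $0\prec\bar P\prec I$ and $\mathcal E(\bar P)\le\frac4d\log(1/\pi)$.

The probability of a transcript is the product of the probabilities of its $M$ factors. Sum over the workers and take expectations. The entropy of a prefix-free transcript is at most its expected length. ∎

Call a state of the board *clean* if
$$\operatorname{Var}(\langle E,P_j\rangle\mid\text{board})\le\eta\|E\|_F^2\quad\text{for all matrices }E\text{ and all }j,\tag{4}$$
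where $\eta=8k_0/d$ and $k_0=\lceil\log_2(2d+1)\rceil$. By concentration, the empty board is clean when $d$ is large.

The idea of cleaning a protocol by revealing high-variance directions is due to Girish, Sinha, Tal and Wu [GSTW].

**Lemma 5.** A protocol with at most $Td$ bits can be modified so that the board is clean after every turn. The speakers, the number of turns and the output are unchanged. The expected number of bits is at most $2Td$.

*Proof.* After her message, the speaker $j$ repeats the following step while (4) fails for her. She takes a violating $E$ with $\|E\|_F=1$, chosen as a function of the board. She then writes $\lfloor\langle E,P_j\rangle/\sqrt\eta\rfloor$ using $k_0$ bits. The other workers' laws do not change, and the original protocol ignores these extra words.

After such a word, the conditional variance of $\langle E,P_j\rangle$ is at most $\eta/4$. The word thus raises the submartingale $\sum_j\|\bar P_j-pI\|_F^2$ by at least $3\eta/4$ in conditional expectation.

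Cap the number of extra words at any finite value, and let $Q$ be their expected number. Lemma 4 gives
$$\tfrac34\eta Q\le\tfrac2d(Td+k_0Q),$$
so $k_0Q\le Td/2$. This bound does not depend on the cap. By monotone convergence, cleaning terminates almost surely and satisfies the same bound. ∎

## 4. Every protocol plays a pile game

**The game.** There are $M$ piles with positive sizes $s_1,\dots,s_M$. A move chooses a pile $i$ and an amount $0\le\ell<s_i$. It removes $\ell$ from pile $i$ and adds $a\ell$ to every other pile. The move costs $\ell/s_i$, with $s_i$ measured before the move.

Since $(M-1)a=z^2$, a move lowers the total by exactly $\gamma\ell$.

**Proposition 6.** There is an absolute constant $C_0\ge10^4$ with the following property. Let $\kappa\ge C_0M$, $\varepsilon\le1/C_0$ and $\Gamma=\kappa/\varepsilon$. Suppose that a protocol solves the problem on quadratic inputs with at most $N$ turns and $Td$ bits, where
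$$T\ge1,\qquad \min(N,T)\le\Gamma,\qquad \frac{T\log d}{d}\le\Gamma^{-C_0}.$$
Then some play with at most $N$ moves takes the total from at least $1/2$ to at most $5\varepsilon$. If $T\le\Gamma$, this play costs $O(T)$.

The rest of this section proves the proposition.

### 4.1 Setup

Run the protocol on the hard instance, and halt it if it exceeds its budgets on an input outside the promise. By Lemma 3, the promise holds with probability at least $0.99$. We can therefore fix the random coins so that the protocol succeeds with probability at least $0.6$.

We may assume $\|\hat x\|\le2/(M\mu_0)$, because a longer output is worse than $0$. Pad the protocol to exactly $N$ turns and apply Lemma 5.

Let $\mathcal F_n$ be generated by the board after turn $n$. Let $i_n$ be the speaker at that turn, which is $\mathcal F_{n-1}$-measurable. Put
$$\bar Y_j(n)=\mathbb E[Y_j\mid\mathcal F_n],\qquad D^j_n=\bar Y_j(n)-\bar Y_j(n-1).$$
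Then $\bar Y_j(0)=0$, and $D_n^j=0$ unless $j=i_n$. Since $z/q\le2$, Lemmas 4 and 5 give
$$\mathbb E\sum_j\mathcal E(\bar P_j(N))\le8T,\qquad \mathbb E\sum_{j,n}\|D^j_n\|_F^2=\mathbb E\sum_j\|\bar Y_j(N)\|_F^2\le16T.\tag{5}$$

**The shadow iteration.** Start from $y_j(0)=0$ and define
$$v_j(n)=b+\sum_{k\ne j}y_k(n),\qquad y_j(n)=y_j(n-1)+D_n^j\,v_j(n-1).$$
These are martingales. Only $y_{i_n}$ changes at turn $n$. Call its increment $g_n$, and set
$$\ell_n=\|g_n\|^2,\qquad \Lambda_j(n)=\sum_{t\le n:\ i_t=j}\ell_t,\qquad \Lambda=\sum_j\Lambda_j.$$

Let $\sigma$ be the first $n$ at which
$$\sum_j\|y_j(n)\|^2>\Gamma\qquad\text{or}\qquad\sum_j\|\bar Y_j(n)\|_F^2>\Gamma T,$$
with $\sigma=N$ if there is no such $n$. Since $\|D_n^j\|_{\rm op}\le2$, the vectors $y_j$ and $v_j$ have norm at most $\Gamma^{O(1)}$ up to and including time $\sigma$.

**Error terms.** Put $\omega=\eta T=O(\Gamma^{-C_0})$. Call a random variable $X$ *negligible* if
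$$\mathbb E|X|\le\Gamma^{O(1)}\omega^{\Omega(1)},$$
with exponents independent of $C_0$.

Negligibility is preserved by square roots, by sums of $\Gamma^{O(1)}$ terms, and by multiplication by variables bounded by $\Gamma^{O(1)}$. We use these operations a bounded number of times and choose $C_0$ last. For processes, $X\approx X'$ means that $\max_{n\le\sigma}\|X(n)-X'(n)\|$ is negligible.

### 4.2 Increments are nearly orthogonal to the past

A *test vector* is one of the processes $b$, $y_k$, $v_k$, $\bar P_kv_k$ or $(I-\bar P_k)v_k$. A *test matrix* is some $\bar Y_k$ or the transpose of a test vector.

**Lemma 7.** For every $j$, every test matrix $A$ and every test vector $u$, the sum
$$\sum_{n\le\sigma}\|A(n-1)\,D^j_n\,u(n-1)\|^2$$
is negligible.

*Proof.* Let $t$ be a stopping time. On the event $t<\sigma$, orthogonality of martingale increments gives
$$\begin{aligned}
\mathbb E\Big[\sum_{n>t}\|A(t)D_n^ju(t)\|^2\,\Big|\,\mathcal F_t\Big]
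&\le\mathbb E\big[\|A(t)(Y_j-\bar Y_j(t))u(t)\|^2\mid\mathcal F_t\big]\\
&\le4\eta\|A(t)\|_F^2\|u(t)\|^2\\
&\le\Gamma^{O(1)}\omega.
\end{aligned}\tag{6}$$
The second inequality applies (4) to each row of $A(t)$.

If $N\le\Gamma$, sum (6) over $t=0,\dots,N-1$, and the proof is complete.

Otherwise $T\le\Gamma$. We divide time into blocks on which $A$ and $u$ barely move. Consider the Euclidean martingale $W=(\bar Y_k,y_k)_{k\le M}$, stopped at $\sigma$. By (5), $\mathbb E\|W(\sigma)\|^2\le\Gamma^{O(1)}$.

Put $\theta=\omega^{1/4}$ and $t_0=0$. While $t_m<\sigma$, let $t_{m+1}$ be the first $n>t_m$ such that $\|W(n)-W(t_m)\|\ge\theta$ or $n=\sigma$. The block increments of $W$ are orthogonal, and all but the last have norm at least $\theta$. The expected number of blocks is therefore at most $1+\Gamma^{O(1)}/\theta^2$.

For $t_m<n\le t_{m+1}$, we have $\|W(n-1)-W(t_m)\|<\theta$. Before time $\sigma$, both $A$ and $u$ are bounded by $\Gamma^{O(1)}$ and are $\Gamma^{O(1)}$-Lipschitz functions of $W$. Hence
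$$\|A(n-1)D^j_nu(n-1)\|^2\le2\|A(t_m)D^j_nu(t_m)\|^2+\Gamma^{O(1)}\theta^2\|D_n^j\|_F^2.$$
Apply (6) once per block, and apply (5) to the last term. The expected total is at most
$$\Gamma^{O(1)}(\omega/\theta^2+\theta^2)\le\Gamma^{O(1)}\sqrt\omega.\qquad∎$$

### 4.3 The residuals follow the game

Define worker $j$'s *residual* as
$$\rho_j(n)=\mathbb E\big[\|(Y_j-\bar Y_j)v_j\|^2\mid\mathcal F_n\big]=\frac{z^2}{q^2}\,v_j^\top\bar P_j(I-\bar P_j)v_j\ \ge0,\tag{7}$$
with all processes evaluated at time $n$. Also define
$$r_j=a(1+\Lambda-\Lambda_j)-\Lambda_j.$$
At turn $n$, the value $r_{i_n}$ falls by $\ell_n$ and every other $r_j$ rises by $a\ell_n$, exactly as in the game. Moreover,
$$\sum_jr_j=z^2/q-\gamma\Lambda.\tag{8}$$

**Lemma 8.** For every $j$,
$$\bar Y_jv_j\approx y_j,\qquad \langle y_j,v_j\rangle\approx0,\qquad \|v_j\|^2\approx1+\Lambda-\Lambda_j,\qquad \rho_j\approx r_j.$$
Furthermore, $\Pr(\sigma<N)\le0.01$.

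*Proof.* Consider $y_j-\bar Y_jv_j$. If $i_n=j$, then $v_j$ is unchanged, and both terms increase by $g_n$. If $i_n\ne j$, then $y_j$ and $\bar Y_j$ are unchanged, so the increment is $-\bar Y_j(n-1)g_n$.

This process is therefore a martingale starting at zero. By Lemma 7, the sum of its squared increments up to $\sigma$ is negligible. Doob's $L^2$ inequality gives the first claim.

The same argument applies to
$$\langle b,y_j\rangle,\qquad \langle y_j,y_k\rangle\ \ (k\ne j),\qquad \|y_j\|^2-\Lambda_j.$$
Indeed, only one of the vectors $y_k$ changes in each turn. Each nonzero increment is thus one or two times the inner product of $g_n$ with a test vector at time $n-1$. All three processes are $\approx0$, which proves the second and third claims.

By (3),
$$\rho_j=a\|v_j\|^2-c\langle v_j,\bar Y_jv_j\rangle-\|\bar Y_jv_j\|^2.$$
The preceding estimates now give $\rho_j\approx r_j$.

Since $\rho_j\ge0$, equation (8) gives
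$$\mathbb E\sum_j\|y_j(\sigma)\|^2=\mathbb E\Lambda(\sigma)\le3/\gamma\le3\sqrt\kappa.$$
Markov's inequality and (5) show that $\Pr(\sigma<N)\le(3\sqrt\kappa+16)/\Gamma\le0.01$. ∎

### 4.4 The residuals bound the error of any output

**Lemma 9.** On the event $\sigma=N$, up to a negligible error,
$$h(\hat x)-\min h\ge\frac q2\sum_jr_j(N).$$

*Proof.* Evaluate all processes at time $N$. For $w\in\{\hat x,v_j\}$, both $w$ and $v_j$ are $\mathcal F_N$-measurable. On $\{\sigma=N\}$ they have norm at most $\Gamma^{O(1)}$. By (4), $w^\top(Y_j-\bar Y_j)v_j$ is negligible on this event. Lemma 8 then shows that
$$\langle\hat x,\ y_j-Y_jv_j\rangle\quad\text{and}\quad v_j^\top Y_jv_j\quad\text{are negligible there.}\tag{9}$$

Put $u_j=(pI-qY_j)v_j$. The Fenchel–Young inequality gives
$$h(\hat x)\ge\Big\langle\sum_ju_j-b,\ \hat x\Big\rangle-\frac12\sum_ju_j^\top H_j^{-1}u_j.\tag{10}$$
We have $\sum_ju_j-b=q\sum_j(y_j-Y_jv_j)$, so the first term is negligible. By (3),
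$$\begin{aligned}u_j^\top H_j^{-1}u_j&=v_j^\top(pI-qY_j)(I+Y_j)v_j\\&=p\gamma\|v_j\|^2+(p-q+qc)\,v_j^\top Y_jv_j.\end{aligned}$$
By (8), (9) and Lemma 8, the sum over $j$ equals
$$\gamma(1+q\Lambda)=1-q\sum_jr_j$$
up to a negligible error. Combine this with (10) and Lemma 3. ∎

### 4.5 Moves cost information

For positive definite $A$ and $A'$, let
$$\operatorname{St}(A',A)=\operatorname{tr}(A^{-1}A')-d-\log\det(A^{-1}A')\ \ge0.$$
For $t>0$, we have $(t-1)^2\le2(1+t)(t-1-\log t)$. Applying this to the eigenvalues of $A^{-1/2}A'A^{-1/2}$ gives
$$(A'-A)A^{-1}(A'-A)\preceq2\operatorname{St}(A',A)\,(A+A').\tag{11}$$

**Lemma 10.** Suppose $T\le\Gamma$. There are nonnegative variables $J_n,\zeta_n,\xi_n$ such that, for $n\le\sigma$,
$$\ell_n\le8J_n\big(\rho_{i_n}(n-1)+\zeta_n\big)+\xi_n.$$
Here $\mathbb E\sum_nJ_n\le8T$, and both $\max_{n\le\sigma}\zeta_n$ and $\sum_{n\le\sigma}\xi_n$ are negligible.

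*Proof.* Write $A=\bar P_{i_n}(n-1)$, $A'=\bar P_{i_n}(n)$, $\Delta=A'-A$ and $v=v_{i_n}(n-1)$. Define
$$J_n=p\operatorname{St}(A',A)+q\operatorname{St}(I-A',I-A).$$
This differs from $\mathcal E(A')-\mathcal E(A)$ by a linear function of $\Delta$ with $\mathcal F_{n-1}$-measurable coefficients. That function has conditional mean zero. Telescoping and (5) give $\mathbb E\sum_nJ_n\le8T$.

Split $v=w_1+w_2$, where $w_1=(I-A)v$ and $w_2=Av$. Then
$$w_1^\top Aw_1+w_2^\top(I-A)w_2=v^\top A(I-A)v.$$
Since $t+1/t\ge2$ for $t>0$,
$$I\preceq pA^{-1}+\frac{A-pI}{p},\qquad I\preceq q(I-A)^{-1}-\frac{A-pI}{q}.$$
Apply these inequalities to $\Delta w_1$ and $\Delta w_2$ respectively, and use (11):
$$\begin{aligned}
\|\Delta w_1\|^2&\le2J_n\big(2w_1^\top Aw_1+|w_1^\top\Delta w_1|\big)+M\|\Delta w_1\|\,\|(A-pI)\Delta w_1\|,\\
\|\Delta w_2\|^2&\le2J_n\big(2w_2^\top(I-A)w_2+|w_2^\top\Delta w_2|\big)+M\|\Delta w_2\|\,\|(A-pI)\Delta w_2\|.
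\end{aligned}$$
Now $\ell_n\le2(z/q)^2(\|\Delta w_1\|^2+\|\Delta w_2\|^2)$. By (7), the claimed inequality holds with
$$\zeta_n=4\sum_{k=1}^2|w_k^\top\Delta w_k|,\qquad \xi_n=8M\sum_{k=1}^2\|\Delta w_k\|\,\|(A-pI)\Delta w_k\|.$$

The $w_k$ are test vectors. The matrices $\Delta$ and $A-pI$ equal $-q/z$ times $D_n^{i_n}$ and $\bar Y_{i_n}(n-1)$. Lemma 7 therefore shows that $\sum_{n\le\sigma}\zeta_n^2$ and $\sum_{n\le\sigma}\|(A-pI)\Delta w_k\|^2$ are negligible.

Finally, $\mathbb E\sum_{n\le\sigma}\|\Delta w_k\|^2\le\Gamma^{O(1)}$ by (5). Cauchy–Schwarz shows that $\sum_{n\le\sigma}\xi_n$ is negligible. ∎

### 4.6 Proof of Proposition 6

Let $\delta=\varepsilon/(4M)$. For large $C_0$, Markov's inequality shows that all of the following hold together with probability at least $0.9$:

- $\sigma=N$, and $|\rho_j(n)-r_j(n)|\le\delta$ for all $j$ and $n$.
- The error in Lemma 9 is at most $\delta$.
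- If $T\le\Gamma$, then $\max_n\zeta_n\le\delta$, $\sum_n\xi_n\le\delta$ and $\sum_nJ_n\le800T$.

Fix an input on which these statements hold and the protocol succeeds. Put $s_j(n)=r_j(n)+2\delta$. These numbers are at least $\delta$, so the moves $(i_n,\ell_n)$ form a legal play.

The initial total is at least $z^2/q\ge1/2$. By Lemma 9, the final total is at most
$$4(\varepsilon+\delta)+2M\delta\le5\varepsilon.$$
If $T\le\Gamma$, Lemma 10 bounds the cost by
$$\sum_n\frac{\ell_n}{s_{i_n}(n-1)}\le8\sum_nJ_n+\frac1\delta\sum_n\xi_n=O(T).\qquad∎$$

## 5. The lower bounds

**Lemma 11.** Assume (2). A play that divides the total by at least $e^K$, with $K\ge2$, costs at least $MK/(1000\gamma)$.

*Proof.* Divide the play into epochs. An epoch that starts with total $s$ ends as soon as the amounts removed during it sum to at least $10s$. Each move removes less than $s$, so this sum is at most $11s$.

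Consider a complete epoch. Fewer than $M/4$ piles exceed $4s/M$ at its start, and the same is true at its end. At least $M/2$ piles are therefore at most $4s/M$ at both times.

Take such a pile, and let $x$ be the amount removed from it during the epoch. It receives at least $a(10s-x)$, so
$$4s/M\ge a(10s-x)-x\ge9s/M-2x.$$
Thus $x\ge2.5s/M$. The pile never exceeds $4s/M+11as\le26s/M$, so its moves cost at least $1/11$ in total. Each complete epoch therefore costs at least $M/22$.

Any epoch, complete or not, multiplies the total by at least $1-11\gamma\ge e^{-22\gamma}$. The number of complete epochs is thus at least
$$\frac K{22\gamma}-1\ge\frac K{44\gamma}.\qquad∎$$

**Proof of Theorem 1(a).** Let $T=\max(1,\text{bits}/d)$. If $T>\Gamma$, the bound is immediate. Otherwise, regard each bit as a turn. For large $C$, Proposition 6 applies. Lemma 11 and (2) give
$$T=\Omega\Big(\frac M\gamma\log\frac1{10\varepsilon}\Big)=\Omega\big(\sqrt{M\kappa}\log(1/\varepsilon)\big).$$
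For large $C$ this forces $T>1$, so the number of bits is $Td$. ∎

**Proof of Theorem 2.** Take the two-worker hard instance and give each function to half of the workers. Two parties can simulate $R$ simultaneous rounds in $N=R+1$ turns. The first sends her messages for round 1, the second sends his for rounds 1 and 2, the first sends hers for rounds 2 and 3, and so on.

If $N>\Gamma$, the bound is immediate. Otherwise Proposition 6 applies. Each move leaves at least a fraction $z^2$ of the total, so $z^{2N}\le10\varepsilon$. For two workers, $z=(\sqrt\kappa-1)/(\sqrt\kappa+1)$, and hence $\log(1/z)\le2/(\sqrt\kappa-1)$. The bound follows. ∎

**The lower bound in Theorem 1(b).** By part (a), it suffices to prove $\Omega(dM\log(1/\varepsilon))$. This is a standard counting argument, as in [TL, AK].

Let $f_j(x)=\frac12\|x-w_j\|^2$, with independent $w_j$ uniform in the unit ball. Fix the coins and all inputs except $w_j$. The output is then determined by the string that worker $j$ writes.

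Each output is correct only for $w_j$ in a ball of radius $M\sqrt{2\varepsilon}\le\varepsilon^{1/4}$. The probability of succeeding while worker $j$ writes at most $k$ bits is thus at most $2^{k+1}\varepsilon^{d/4}$.

Every worker must therefore write $\Omega(d\log(1/\varepsilon))$ bits in expectation. Sum over the workers. ∎

## 6. A matching protocol

We combine a randomized proximal iteration, in the style of Point-SAGA [De], with randomized rounding as in QSGD [AGL+]. The parameters are those of Section 2, now for any $\kappa\ge1$. The functions $f_j$ need not be quadratic.

Put $K=M\kappa/\varepsilon$. Under the hypotheses of Theorem 1(b), $d\ge\log K$.

**Quantizer.** Fix $\nu>0$. Given $u$, let $k\ge0$ be the least integer with $\|u\|\le2^k\nu$. Round each coordinate, without bias, to a neighboring multiple of $2^k\nu/\sqrt d$. The result $\mathcal Q(u)$ satisfies
$$\mathbb E\mathcal Q(u)=u,\qquad \mathbb E\|\mathcal Q(u)\|^2\le2\|u\|^2+\nu^2.$$
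The absolute values of the resulting integers sum to at most $2d$. Unary coding therefore uses $O(d+k)$ bits.

**Protocol.** Maintain public vectors $y_j$, initially zero, and put $x=\sum_jy_j$. In each step, choose a uniformly random worker $j$. She sets $v=x-y_j$ and solves
$$\mu_0\nabla f_j(w)+qw=v.$$
She puts $y'=w-v$ and writes $\mathcal Q(y'-y_j)$. Everyone adds half of this vector to $y_j$. The output is the final $x$.

**Analysis.** Let $x^*$ minimize $F$. The fixed point is $y_j^*=px^*-\mu_0\nabla f_j(x^*)$, and these vectors sum to $x^*$. Tildes denote differences from the fixed point.

For a $\mu_0$-strongly convex, $L_0$-smooth function, a gradient difference $\tilde g$ and the corresponding point difference $\tilde w$ satisfy the standard inequality
$$\langle\tilde g-\mu_0\tilde w,\ \tilde g-L_0\tilde w\rangle\le0.$$
Substitute $\tilde w=\tilde v+\tilde y'$ and $\tilde g=\tilde v-q\tilde w$. By (1), this becomes
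$$\|\tilde y'\|^2+c\langle\tilde y',\tilde v\rangle\le a\|\tilde v\|^2.\tag{12}$$

Put
$$\Sigma=\sum_j\|\tilde y_j\|^2,\qquad V=c\|\tilde x\|^2+(2-c)\Sigma.$$
Let $V'$ be the value of $V$ after the exact replacement $y_j\leftarrow y'$. By (12),
$$c\|\tilde v+\tilde y'\|^2+(2-c)\|\tilde y'\|^2\le(c+2a)\|\tilde v\|^2.$$
Also, $\sum_j\|\tilde x-\tilde y_j\|^2=(M-2)\|\tilde x\|^2+\Sigma$. Averaging over $j$ gives
$$M\,\mathbb EV'\le(c+2a)\big((M-2)\|\tilde x\|^2+\Sigma\big)+(M-1)(2-c)\Sigma.$$
Since $a(M-2)=zc$ and $c+2a\le z(2-c)$, the right side is at most $(M-1+z)V$.

As a function of $y_j$, the quantity $V$ is quadratic with leading term $2\|y_j\|^2$. The quantized half-step therefore satisfies
$$\mathbb EV_{\rm new}\le\frac{V+\mathbb EV'}2+\frac{\nu^2}2\le\Big(1-\frac{1-z}{2M}\Big)V+\frac{\nu^2}2.$$

The promise gives $V\le K^{O(1)}$ initially, and we always have $F(x)-\min F\le\kappa MV/2$. The definition of $z$ gives $1/(1-z)\le2+\sqrt{2\kappa/M}$. Take $\nu$ to be a sufficiently small inverse power of $K$. After
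$$O\big((M+\sqrt{M\kappa})\log K\big)$$
steps, the expected error is at most $\varepsilon/10$.

Since $\|y'-y_j\|^2\le2(V+V')$, the quantizer's exponent has mean $O(\log K)$. Each step thus costs $O(d)$ bits in expectation. Abort when the cost exceeds ten times its expected bound. The failure probability is at most $1/5$.

Finally, $\log K=O(\log(1/\varepsilon))$ under the hypotheses of Theorem 1(b), which completes its proof. ∎

## 7. Consequences

**Sparse learning after identification.** Consider the problem of [GIMA], with regularizer $\lambda\|x\|_1$ for any $\lambda>0$. Suppose that $s^\star\le d$ satisfies the dimension condition of Theorem 1(a), and that its other hypotheses hold. Then
$$\Omega\big(s^\star\sqrt{M\kappa}\log(1/\varepsilon)\big)$$
bits are necessary, even if the optimal support and signs are given for free.

To see this, take the hard functions $f_j$ in dimension $s^\star$. Write $x=(x',x'')$ with $x'\in\mathbb R^{s^\star}$, and give worker $j$ the function
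$$f_j(x'-2\cdot\mathbf 1)-\lambda\langle\mathbf 1,x'\rangle+\tfrac12\|x''\|^2.$$
The regularized objective is at least $F(x'-2\cdot\mathbf 1)$, with equality when $x'\ge0$ and $x''=0$.

Under the promise, the minimizer of $F$ has norm at most $\sqrt2$. The regularized solution is therefore positive on the first $s^\star$ coordinates, zero elsewhere, and nondegenerate. The starting point $(2\cdot\mathbf 1,0)$ has error at most $1$, and any $\varepsilon$-solution yields an $\varepsilon$-solution for $F$.

**Smooth convex problems.** Suppose the $f_j$ are convex and $L$-smooth, and a minimizer has norm at most $B$. If $LB^2/\varepsilon$ exceeds a large constant times $M$, and $d$ exceeds a fixed power of $LB^2/\varepsilon$, then
$$\Omega\big(d\sqrt{MLB^2/\varepsilon}\big)$$
bits are necessary. This is Theorem 1(a) at constant accuracy, with $L=\kappa$ and $B=\sqrt2$, followed by rescaling.

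**Lipschitz convex problems.** Suppose the $f_j$ are convex and $G$-Lipschitz on a ball of radius $B$. If $GB/\varepsilon$ exceeds a large constant times $\sqrt M$, and $d$ exceeds a fixed power of $GB/\varepsilon$, then
$$\Omega\big(d\sqrt M\,GB/\varepsilon\big)$$
bits are necessary.

For the proof, take constant accuracy and $B^2=8/\gamma$. Give worker $j$ the function
$$M\max_{\|u\|^2\le4p/\gamma}\Big(\langle u,x\rangle-\tfrac12u^\top H_j^{-1}u\Big)-\langle b,x\rangle.$$
It is convex with $G=O(\sqrt{M/\gamma})$, so $GB=O(\sqrt\kappa)$. The average of these functions is at most $h$. Under the promise, the ball contains the minimizer of $h$, by (2).

By (3), (8), (9) and Lemma 8, the dual vectors in Lemma 9 satisfy
$$\|u_j\|^2=(p^2+q^2a)\|v_j\|^2\le3p/\gamma$$
up to negligible errors. With high probability they are feasible in the maximum above, so (10) also holds for the new objective. The rest of the proof is unchanged, and rescaling gives the claim.

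**Streaming least squares.** For two workers, the hard instance is a regularized least-squares problem. Its data rows are scaled orthonormal bases of the ranges of $P_1$ and $P_2$. An $R$-pass algorithm with $S$ bits of memory gives a protocol with $2R$ turns and $2RS$ bits. Under the hypotheses of Theorem 2, an algorithm with memory
$$S\le\frac{d^2}{(\kappa/\varepsilon)^{C+2}\log d}$$
therefore needs $\Omega(\sqrt\kappa\log(1/\varepsilon))$ passes.

## 8. Limitations

The exponent in the condition $d\ge(\kappa/\varepsilon)^C$ has not been optimized. Some condition of this kind is necessary, because quadratics can be solved with $\tilde O(Md^2)$ bits. The proof does not reach the regime $d\approx\sqrt\kappa$. It also does not determine the cost of finding an unknown sparse support. The constant-factor upper bound is for the blackboard model, while the lower bounds also hold for point-to-point communication.
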